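\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}

\title{A short proof of strong uniqueness for Hilbert space SDEs\\
with nonregular drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Da Prato, Flandoli, R\"ockner and Veretennikov proved pathwise uniqueness,
from almost every starting point, for stochastic evolution equations with
cylindrical noise, a convex potential and a bounded Borel drift. We give a
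short proof of their theorem. It rests on one dimension-free estimate for the
flow of a smooth equation in $\R^d$, obtained by Gaussian integration by parts.
The proof works for every starting point and needs no second derivative of the
potential. A supplementary argument treats potentials with infinite values,
such as those of reaction--diffusion equations.
\end{abstract}

\section{Introduction}\label{s:intro}

Let $(H,\langle\cdot,\cdot\rangle,|\cdot|)$ be a real separable Hilbert space.
We study the equation
\begin{equation}\label{SDE}
dX_t=\bigl(AX_t-\nabla V(X_t)+B(X_t)\bigr)\,dt+dW_t,\qquad X_0=z,
\end{equation}
under the following hypotheses.

\medskip
(H1) The operator $A$ is self-adjoint, $A\le-\omega I$ for some $\omega>0$, and
$A^{-1}$ has finite trace.

(H2) The function $V:H\to(-\infty,\infty]$ is proper, convex, lower
semicontinuous and bounded below. We write $D_V$ for the set of its points of
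G\^ateaux differentiability. These are the $x$ with $V(x)<\infty$ for which some
$\nabla V(x)\in H$ satisfies
\begin{equation}\label{gateaux}
\lim_{s\to0}\frac{V(x+sh)-V(x)}{s}=\langle\nabla V(x),h\rangle
\qquad\text{for all }h\in H.
\end{equation}
Outside $D_V$ we put $\nabla V=0$.

(H3) $\gamma(D_V)=1$, where $\gamma$ is the Gaussian measure
$N(0,-\frac12A^{-1})$.

(H4) The map $B:H\to H$ is bounded and Borel.

(H5) $W$ is a cylindrical Brownian motion in $H$ relative to a normal
filtration $(\F_t)$ on a probability space $(\Omega,\F,\PP)$.

\begin{remark}
This is the setting of \cite{DFRV}; for \eqref{gateaux} see Remark~1.2(i) there.
The only difference is that our (H3) is weaker. Both alternatives (H3) and
(H3)$'$ of \cite{DFRV} ask in addition for $V\in L^{2+\eps}(\gamma)$,
$\nabla V\in L^2(\gamma;H)$ and a bound on a second derivative of $V$.
\end{remark}

\begin{definition}\label{d:sol}
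A \emph{solution} of \eqref{SDE} is a continuous adapted $H$-valued process
$X$, on a space as in (H5), with two properties:
\begin{itemize}
\item[(i)] $X_s\in D_V$ holds $ds\otimes\PP$-a.e., and
$\int_0^T|\langle\nabla V(X_s),h\rangle|\,ds<\infty$ a.s.\ for each $T>0$ and
$h\in D(A)$;
\item[(ii)] for each $t\ge0$ and $h\in D(A)$, almost surely,
\[
\langle X_t,h\rangle=\langle z,h\rangle+\int_0^t\bigl(\langle X_s,Ah\rangle
+\langle B(X_s)-\nabla V(X_s),h\rangle\bigr)\,ds+\langle W_t,h\rangle .
\]
\end{itemize}
It is \emph{strong} if it is adapted to the normal filtration $(\F^W_t)$ of $W$.
\end{definition}

\begin{theorem}\label{t:main}
Assume \textup{(H1)--(H5)} and let $z\in H$. Any two solutions of \eqref{SDE}
on the same filtered space and with the same $W$ are indistinguishable. Every
solution is strong, and all solutions starting from $z$ have the same law.
\end{theorem}

For $z$ in a Borel set $\Xi$ with $\gamma(\Xi)=1$, this is the main theorem of
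Da Prato, Flandoli, R\"ockner and Veretennikov \cite[Theorem~1.5]{DFRV}. Thus one
may take $\Xi=H$ there. The case $V=0$, also for almost every $z$, is due to
Da Prato, Flandoli, Priola and R\"ockner \cite{DFPR13,DFPR15}. These papers carry
the change of variables of Zvonkin \cite{Z} and Veretennikov \cite{V} to infinite
dimensions. The simplest earlier proof that we know is the one in \cite{DFRV}.
It requires Lipschitz and maximal regularity estimates for a Kolmogorov equation
on $H$, quasi-regular Dirichlet forms, an It\^o formula for nonsmooth functions
and the Yamada--Watanabe theorem.

We use none of these tools, and no result of \cite{DFPR13,DFPR15,DFRV}. We show
directly that every solution is a limit of solutions of smooth equations, which
are chosen in advance. There are three steps.

First, Baire's theorem shows that $\nabla V$ is bounded along every continuous
path. The whole nonlinearity can therefore be handled as one Borel drift.

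Second, for a smooth drift in $\R^d$, the second moments of the derivative of
the flow solve a closed linear parabolic system. We estimate them in $L^2$ with
respect to the law of the Ornstein--Uhlenbeck process started at $z$. One
integration by parts removes the derivative of the drift, and no constant
depends on $d$.

Third, the variation of constants formula of Alekseev and Gr\"obner \cite{A,G}
expresses the difference between an arbitrary solution and a smooth one through
this derivative and the difference of the drifts.

The work closest in method is that of Beck, Flandoli, Gubinelli and Maurelli
\cite{BFGM}. The idea of making energy estimates on moments of derivatives, and
of deducing uniqueness by duality, is theirs. They apply it to stochastic
transport equations in $\R^d$; see \cite{KSS,LZ} for later developments. What we
add is a form of the estimate which is free of the dimension and is adapted to a
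single starting point. Estimates in $L^2$ for the laws of an Ornstein--Uhlenbeck
process with a fixed starting point are also used by Lu, Yang and Li \cite{LYL},
to prove uniqueness in law. Pathwise uniqueness from every point of $H$ is known
for H\"older and Dini continuous drifts; see \cite{W,ABGS,LYL} and the references
there. For general bounded Borel drifts, the recent papers \cite{ABGS,LYL} record
only the result for almost every point.

Sections~\ref{s:apriori}--\ref{s:proof} carry out the three steps and contain the
entire proof of Theorem~\ref{t:main}. The last two sections are a supplement,
included for the following reason. The first step reveals that (H2) and (H3)
force $V$ to be finite everywhere. The reaction--diffusion potentials of
\cite[Section~7.1]{DFRV} are in general not finite, and for them $\nabla V$ has to
be read as a subgradient. Section~\ref{s:singular} extends the proof to that
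reading, and Section~\ref{s:appl} treats the example.

We now fix some notation. Let $(e_k)$ be an orthonormal basis with
$Ae_k=-\lambda_ke_k$, and put $x^k=\langle x,e_k\rangle$. Let $\pi_d$ be the
projection onto $H_d=\operatorname{span}(e_1,\dots,e_d)\cong\R^d$. For matrices and
other arrays, $|\cdot|$ is the Euclidean norm of the entries. Given a Borel map
$F:H\to H$, we read the equation
\begin{equation}\label{SDEF}
dX_t=\bigl(AX_t+F(X_t)\bigr)\,dt+dW_t,\qquad X_0=z,
\end{equation}
coordinate by coordinate. A solution has \emph{finite energy} if
$\int_0^T|F(X_t)|^2dt<\infty$ a.s.\ for all $T$. The solution for $F=0$ is the
Ornstein--Uhlenbeck process $Z=Z^z$. By (H1), $Z_t\in H$ a.s.\ for each $t$, so
\[
m=m_z:=\int_0^\infty e^{-t}\operatorname{Law}(Z^z_t)\,dt
\]
is a probability measure on $H$. For $Z$ and the other auxiliary processes we
need continuity only of the coordinates.

We call $G:H\to H$ a \emph{smooth field} if, for some $d$ and hence for all larger
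$d$, we have $G=\pi_d\circ G\circ\pi_d$ and $G|_{H_d}\in C_b^\infty$. Every Borel
field bounded by $N$ is a limit in $L^2(m;H)$ of smooth fields bounded by $N$.
Indeed, approximate it by a continuous field $f$ with the same bound, pass to
$\pi_d\circ f\circ\pi_d$, and mollify on $H_d$.

\section{A priori properties of solutions}\label{s:apriori}

The first lemma uses the classical Baire argument for the continuity of convex
functions; compare \cite[Proposition~3.3]{P}.

\begin{lemma}\label{l:baire}
The function $V$ is finite on $H$, and $\nabla V$ is bounded on compact sets.
Hence, with $F=B-\nabla V$, every solution of \eqref{SDE} satisfies
$\sup_{t\le T}|F(X_t)|<\infty$ a.s.\ for all $T$.
\end{lemma}

\begin{proof}
Fix $x\in D_V$. The set
\[
C=\bigl\{h:\ \max(V(x+h),V(x-h))\le V(x)+1\bigr\}
\]
is closed, convex and symmetric, and $\bigcup_n nC=H$ by \eqref{gateaux}. By
Baire's theorem it contains a ball $\{|h|\le3r\}$ with $r>0$.

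Let $y\in H$. Since $\gamma$ has full support, $D_V$ is dense, so there is
$y'\in D_V$ with $|2y-x-y'|\le r$. For $|h|\le r$, the point $y+h$ is the midpoint
of $y'$ and $x+(2y-x-y'+2h)\in x+C$. Therefore
\[
V(y+h)\le M:=\tfrac12\bigl(V(y')+V(x)+1\bigr).
\]
If $u\in D_V$, $|u-y|\le r/2$ and $|h|\le r/2$, convexity gives
$\langle\nabla V(u),h\rangle\le V(u+h)-V(u)\le M-\inf V$. So $\nabla V$ is bounded
near every point, and thus on compact sets such as $\{X_t:t\le T\}$.
\end{proof}

In the next lemma a process on $[0,T]$ is viewed, through its coordinates, as a
random element of $C([0,T])^{\N}$.

\begin{lemma}\label{l:girsanov}
If $X$ is a solution of \eqref{SDEF} with finite energy, its law on $[0,T]$ is
absolutely continuous with respect to that of $Z$. In particular, for Borel sets
$E_n$ of paths, $\PP(Z\in E_n)\to0$ implies $\PP(X\in E_n)\to0$.
\end{lemma}

\begin{proof}
Let $\tau_N=T\wedge\inf\{t:\int_0^t|F(X_s)|^2ds\ge N\}$. By the theorems of Novikov
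and Girsanov, $W_t+\int_0^{t\wedge\tau_N}F(X_s)\,ds$ is a cylindrical Brownian motion
under a measure equivalent to $\PP$. On $\{\tau_N=T\}$, the process $X$ coincides on
$[0,T]$ with the Ornstein--Uhlenbeck process driven by this Brownian motion. Hence
$\PP(Z\in E)=0$ implies $\PP(X\in E,\ \tau_N=T)=0$. Let $N\to\infty$.
\end{proof}

\section{A dimension-free estimate for smooth flows}\label{s:flow}

Let $G$ be a smooth field, regarded as a map of $H_d$ into itself. Let
$\xi_{s,t}(x)$, for $s\le t$ and $x\in H_d$, be the flow of
\[
d\xi=\bigl(A\xi+G(\xi)\bigr)\,dt+d(\pi_dW).
\]
We write $\xi_t=\xi_{0,t}$ and $J_t=D\xi_t$, and we put
\begin{equation}\label{K}
\Lambda_t(x)=13\int_0^t|G(\xi_r(x))|^2dr,\qquad
K_T(G)=\sup_x\E\,e^{\Lambda_T(x)}\le e^{13T\|G\|_\infty^2}.
\end{equation}
The number $K_T(G)$ does not change when $d$ is increased. Fix a unit vector
$h\in H_d$, and define symmetric matrices $S_t(x)$ by
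\begin{equation}\label{S}
\langle S_t(x)v,v\rangle=\E\bigl[e^{-\Lambda_t(x)}\langle J_t(x)v,h\rangle^2\bigr],
\qquad v\in H_d.
\end{equation}
The weight $e^{-\Lambda_t}$ is there to absorb the terms containing $G$ in the
computation below. By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
\E\,|\langle J_t(x)v,h\rangle|\le K_T(G)^{1/2}\,|S_t(x)|^{1/2}\,|v|,\qquad t\le T.
\end{equation}

\begin{lemma}\label{l:key}
For every $z\in H$ and $0<s\le T$,
\[
\E\,|S_{T-s}(\pi_dZ_s)|^2\le\sqrt{T/s}.
\]
\end{lemma}

\begin{proof}
\emph{Step} 1 (The equation for $S$). By Gronwall's lemma, each $x$-derivative of
$\xi_t(x)$ of order at least one is bounded on $[0,T]\times H_d$ by a deterministic
constant. So $S$ and its $x$-derivatives are bounded and continuous there. The flow
property and the independence of increments give
\[
S_{t+\eps}(x)=\E\bigl[e^{-\Lambda_\eps(x)}J_\eps(x)^*\,S_t(\xi_\eps(x))\,J_\eps(x)\bigr].
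\]
Apply It\^o's formula in $\eps$, using $\dot J=(A+DG(\xi))J$. With
$L=\frac12\Delta+\langle Ax,\nabla\rangle$ we obtain
\begin{equation}\label{PDE}
\partial_tS=LS+\langle G,\nabla\rangle S+(A+DG)^*S+S(A+DG)-13|G|^2S.
\end{equation}
This holds first for the right derivative in $t$. That derivative is continuous,
so $S$ is $C^1$ in $t$.

\emph{Step} 2 (Gaussian integration by parts). Let $\mu_s$ be the law of $\pi_dZ_s$.
It is a product of Gaussian measures with means $a_i=e^{-\lambda_is}z^i$ and variances
$q_i=(1-e^{-2\lambda_is})/(2\lambda_i)$. Note that
\[
\frac1{q_i}=2\lambda_i+\frac{2\lambda_i}{e^{2\lambda_is}-1}\le2\lambda_i+\frac1s .
\]
The adjoint of $\partial_i$ in $L^2(\mu_s)$ is $\partial_i^*=-\partial_i+(x^i-a_i)/q_i$,
and $\partial_i\partial_l^*=\partial_l^*\partial_i+q_i^{-1}1_{\{i=l\}}$. From now on $S$
stands for $S_{T-s}$. Put $\delta_j=\sum_i\partial_i^*S_{ij}$. The commutation rule gives
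the usual identity for the Gaussian divergence (compare \cite[Section~1.3]{N}), and
with it the bound
\begin{equation}\label{div}
\begin{split}
\int|\delta|^2d\mu_s
&=\int\Bigl(\sum_{i,j,l}\partial_lS_{ij}\,\partial_iS_{lj}
 +\sum_{i,j}q_i^{-1}S_{ij}^2\Bigr)d\mu_s\\
&\le\int\Bigl(|\nabla S|^2+2\sum_{i,j}\lambda_iS_{ij}^2+\frac{|S|^2}{s}\Bigr)d\mu_s .
\end{split}
\end{equation}

\emph{Step} 3 (The energy inequality). Let $y(s)=\int|S|^2d\mu_s$. The process
$\pi_dZ$ has generator $L$, and $L|S|^2=2\sum_{i,j}S_{ij}LS_{ij}+|\nabla S|^2$. So It\^o's
formula, \eqref{PDE} and the symmetry of $S$ yield
\begin{equation}\label{energy}
y'(s)=\int\Bigl(|\nabla S|^2+4\sum_{i,j}\lambda_iS_{ij}^2+26|G|^2|S|^2\Bigr)d\mu_s-I,
\end{equation}
where
\[
I=\sum_{i,j,l}\int\bigl(2G^lS_{ij}\,\partial_lS_{ij}
 +4\,\partial_iG^l\,S_{ij}S_{lj}\bigr)\,d\mu_s .
\]
We move the derivative off $G$ in the last term:
\[
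\sum_{i,j,l}\int\partial_iG^l\,S_{ij}S_{lj}\,d\mu_s
=\int\Bigl(\sum_{j,l}G^lS_{lj}\delta_j
 -\sum_{i,j,l}G^lS_{ij}\,\partial_iS_{lj}\Bigr)d\mu_s .
\]
The Cauchy--Schwarz inequality in the indices, followed by Young's inequality, gives
\[
I\le\int|G||S|\bigl(6|\nabla S|+4|\delta|\bigr)\,d\mu_s
\le\int\Bigl((18+8)|G|^2|S|^2+\tfrac12|\nabla S|^2+\tfrac12|\delta|^2\Bigr)d\mu_s .
\]
Inserting this and \eqref{div} into \eqref{energy}, we find $y'(s)\ge-y(s)/(2s)$.
Thus $\sqrt s\,y(s)$ is nondecreasing on $(0,T]$. Finally $y(T)=1$, because
$S_0=h\otimes h$.
\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

For a smooth field $G$, let $X^G$ be the solution of \eqref{SDEF} with $F=G$. Its first
$d$ coordinates are those of $\xi_t(\pi_dz)$, and the others are those of $Z$. Thus
$X^G_T$ is a fixed measurable function of $W|_{[0,T]}$.

\begin{proposition}\label{p:compare}
Let $X$ be a solution of \eqref{SDEF} with finite energy, and let $T>0$. Suppose that
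smooth fields $G_n$ and Borel sets $\Gamma_n\subset H$ satisfy
\[
K:=\sup_nK_T(G_n)<\infty,\qquad\int_{\Gamma_n}|F-G_n|^2\,dm\to0 .
\]
Put $\Omega_n=\{X_t\in\Gamma_n\text{ for a.e. }t\le T\}$. Then, for every $k$,
\[
1_{\Omega_n}\langle X_T-X_T^{G_n},e_k\rangle\to0\quad\text{in probability.}
\]
\end{proposition}

\begin{proof}
We use the notation of Section~\ref{s:flow} with $G=G_n$, $d=d_n\ge k$ and $h=e_k$. Put
$\rho=\pi_d(F-G_n)$.

\emph{Step} 1 (Variation of constants). Fix a sample path and write $w=\pi_dW$. Let
$\phi_{s,t}$ be the flow of the ordinary differential equation $\dot y=b(t,y)$, where
$b(t,y)=A(y+w_t)+G_n(y+w_t)$. Then $\xi_{s,t}(x)=\phi_{s,t}(x-w_s)+w_t$. The map
$\phi_{s,T}(y)$ is $C^1$ in $(s,y)$, with $\partial_s\phi_{s,T}(y)=-D\phi_{s,T}(y)\,b(s,y)$.
The path $y_s=\pi_dX_s-w_s$ is absolutely continuous, with $\dot y_s=b(s,y_s)+\rho(X_s)$.
The chain rule for $s\mapsto\phi_{s,T}(y_s)$ therefore gives
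\[
\pi_dX_T-\xi_T(\pi_dz)=\int_0^TD\xi_{s,T}(\pi_dX_s)\,\rho(X_s)\,ds .
\]
Consequently $1_{\Omega_n}|\langle X_T-X^{G_n}_T,e_k\rangle|\le\int_0^T\alpha^n_s\,ds$, where
\[
\alpha^n_s=1_{\Gamma_n}(X_s)\,
\bigl|\langle D\xi_{s,T}(\pi_dX_s)\rho(X_s),e_k\rangle\bigr| .
\]

\emph{Step} 2 (Conditioning). The random map $D\xi_{s,T}$ is independent of $\F_s$ and has
the law of $J_{T-s}$. By \eqref{CS},
\begin{equation}\label{cond}
\E[\alpha^n_s\mid\F_s]\le g_n(s,X_s),\qquad
g_n(s,x):=K^{1/2}|S_{T-s}(\pi_dx)|^{1/2}\,1_{\Gamma_n}(x)\,|F(x)-G_n(x)| .
\end{equation}
By the Cauchy--Schwarz inequality and Lemma~\ref{l:key},
\[
\Bigl(\E\int_0^Tg_n(s,Z_s)\,ds\Bigr)^2
\le K\int_0^T(T/s)^{1/4}ds\;\cdot\;e^T\!\int_{\Gamma_n}|F-G_n|^2dm\longrightarrow0 .
\]
Put $R^n_t=\int_0^tg_n(s,X_s)\,ds$. Lemma~\ref{l:girsanov} now shows that $R^n_T\to0$ in
probability.

\emph{Step} 3 (Conclusion). We finish with Lenglart's domination argument \cite{Le}. The
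process $R^n$ is continuous and adapted. So \eqref{cond} gives, for $\eps>0$,
\[
\E\int_0^T1_{\{R^n_s\le\eps^2\}}\,\alpha^n_s\,ds
\le\E\int_0^T1_{\{R^n_s\le\eps^2\}}\,dR^n_s\le\eps^2 .
\]
Hence $\PP(\int_0^T\alpha^n_s\,ds>\eps)\le\eps+\PP(R^n_T>\eps^2)$, and
$\int_0^T\alpha^n_s\,ds\to0$ in probability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $F=B-\nabla V$. For each $N\in\N$, choose smooth fields $G_{N,n}$ bounded by $N$ which
converge to $F1_{\{|F|\le N\}}$ in $L^2(m;H)$ as $n\to\infty$. This choice depends only on
$A$, $F$ and $z$. By \eqref{K}, $K_T(G_{N,n})\le e^{13TN^2}$.

Let $X$ be any solution. By Lemma~\ref{l:baire} it has finite energy, so
Proposition~\ref{p:compare} applies with $\Gamma_n=\{|F|\le N\}$. The event $\Omega_n$ does
not depend on $n$, and by the same lemma its probability tends to $1$ as $N\to\infty$. Thus
\begin{equation}\label{limit}
\lim_{N\to\infty}\limsup_{n\to\infty}
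\E\bigl[1\wedge|\langle X_T-X_T^{G_{N,n}},e_k\rangle|\bigr]=0
\qquad\text{for all }T>0,\ k\in\N .
\end{equation}
The variables $X_T^{G_{N,n}}$ are fixed functions of $W|_{[0,T]}$ and do not involve $X$.
So two solutions with the same $W$ agree a.s.\ at each time, and by continuity they are
indistinguishable. Moreover, \eqref{limit} shows that $X_T$ is $\F^W_T$-measurable. It also
determines the joint law of any finitely many variables $\langle X_{T_i},e_{k_i}\rangle$,
and hence the law of $X$.
\end{proof}

\section{Extension to singular potentials}\label{s:singular}

\subsection{Square integrable drifts}

Boundedness of the drift along paths can be replaced by an integrability condition. For
this we cut off the drift where its potential is large, rather than where the drift itself
is large. This is a version of a familiar device: localization to the Kato class \cite{AM},
combined with Khasminskii's exponential estimate \cite{K}.

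\begin{theorem}\label{t:L2}
Assume \textup{(H1)} and \textup{(H5)}. Let $z\in H$, and let $F:H\to H$ be Borel with
$\int|F|^2dm_z<\infty$. Then the conclusions of Theorem~\ref{t:main} hold for the solutions
of \eqref{SDEF} with finite energy.
\end{theorem}

\begin{proof}
It suffices to find smooth fields $G_{N,n}$ such that every such solution satisfies
\eqref{limit}. Take smooth fields $F_n\to F$ in $L^2(m;H)$. Take a smooth function
$\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$. For
$N\ge1$ put
\[
u(x)=u_{N,n}(x)=100\int_0^\infty e^{-Nt}\,\E|F_n(Z^x_t)|^2dt,\qquad
G=G_{N,n}=\chi(u)F_n .
\]
Since $Z_t^x=e^{tA}x+Z^0_t$, the function $u$ is a $C_b^\infty$ function of the same
coordinates as $F_n$, and $Lu=Nu-100|F_n|^2$. So $G$ is a smooth field. It equals $F_n$ on
$\Gamma_n:=\{u\le\frac12\}$.

Let $\psi=2-e^{-u}$, so that $1\le\psi\le2$. We have $|G|\le|F_n|$, and $u\le1$ wherever
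$G\ne0$. Therefore
\begin{align*}
L\psi+\langle G,\nabla\psi\rangle
&=e^{-u}\bigl(Nu-100|F_n|^2-\tfrac12|\nabla u|^2+\langle G,\nabla u\rangle\bigr)\\
&\le N-99e^{-u}|G|^2\le N-26|G|^2\le(N-13|G|^2)\psi .
\end{align*}
Thus $e^{\Lambda_t-Nt}\psi(\xi_t)$ is a supermartingale, and $K_T(G_{N,n})\le2e^{NT}$. So
Proposition~\ref{p:compare} applies for each $N$.

To obtain \eqref{limit}, it remains to show that
$\sup_n\PP(\sup_{t\le T}u_{N,n}(X_t)>\frac12)\to0$ as $N\to\infty$. By
Lemma~\ref{l:girsanov} we may replace $X$ by $Z$. For $t\le T$, the Markov property gives
\[
u(Z_t)\le\tfrac14+e^T\,\E[\zeta\mid\F_t],\qquad
\zeta:=\int_0^\infty e^{-s}\bigl(100|F_n(Z_s)|^2-N/4\bigr)^+ds .
\]
By Doob's maximal inequality,
\[
\PP\Bigl(\sup_{t\le T}u(Z_t)>\tfrac12\Bigr)\le4e^T\int\bigl(100|F_n|^2-N/4\bigr)^+dm .
\]
The functions $|F_n|^2$ are uniformly integrable, so this tends to $0$ uniformly in $n$.
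\end{proof}

\subsection{Subdifferentials}

Let $V$ satisfy (H2). Let $D$ be the set where its subdifferential $\partial V$ is nonempty.
For $x\in D$ let $\partial^0V(x)$ be the element of $\partial V(x)$ of least norm, and put
$\partial^0V=0$ outside $D$. The map $\partial^0V$ is monotone on $D$ and agrees with
$\nabla V$ on $D_V$.

We recall the standard properties of the Moreau envelopes
$V^\eps(x)=\inf_y\{V(y)+|x-y|^2/(2\eps)\}$; see \cite[Propositions~2.6 and~2.11]{B}. They
have Lipschitz gradients, and $\inf V\le V^\eps\uparrow V$ as $\eps\downarrow0$. On $D$ one
has $|\nabla V^\eps|\le|\partial^0V|$ and $\nabla V^\eps\to\partial^0V$. Outside $D$ one has
$|\nabla V^\eps|\to\infty$. In particular, $D$ and $\partial^0V$ are Borel.

In this subsection, a solution of \eqref{SDE} is a process as in Definition~\ref{d:sol},
with $D$ and $\partial^0V$ in place of $D_V$ and $\nabla V$, whose drift is Bochner
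integrable:
\begin{equation}\label{bochner}
\int_0^T|\partial^0V(X_t)|\,dt<\infty\quad\text{a.s., for all }T .
\end{equation}
For the solutions in Theorem~\ref{t:main}, condition \eqref{bochner} is automatic by
Lemma~\ref{l:baire}. Here it is part of the definition.

\begin{theorem}\label{t:singular}
Assume \textup{(H1), (H2), (H4), (H5)}, $\gamma(D)=1$ and
$\int|\partial^0V|^2d\gamma<\infty$. Then the conclusions of Theorem~\ref{t:main} hold for
all $z$ in a Borel set $\Xi$ with $\gamma(\Xi)=1$.
\end{theorem}

\begin{proof}
The measure $\gamma$ is invariant for $Z$, so $\int m_z\,\gamma(dz)=\gamma$. Hence
$F=B-\partial^0V$ lies in $L^2(m_z;H)$ for all $z$ in a Borel set of full measure. By
Theorem~\ref{t:L2}, it remains to find a Borel set of full measure from which every solution
has finite energy. We use Yosida approximation, as in \cite{DR}. We may assume $V\ge0$.

\emph{Step} 1 (The starting points). Let $V_n=V^{\eps_n}\circ\pi_{d_n}$. Put
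$r_n=|\nabla V_n-\partial^0V|$ on $D$, and $r_n=\infty$ outside $D$. Choosing first $\eps_n$
small and then $d_n$ large, we arrange by dominated convergence that
$\|r_n\|_{L^2(\gamma)}\le1/n$ and $V_n\to V$ $\gamma$-a.e.

Let $Y^n$ solve \eqref{SDEF} with $F=-\nabla V_n$. It consists of a finite dimensional
gradient diffusion with Lipschitz drift and of independent Ornstein--Uhlenbeck coordinates.
So it has the invariant measure $e^{-2V_n}\gamma$. Define
\[
\ell_n(z)=\E\int_0^\infty e^{-t}\bigl(|\nabla V_n|^2+nr_n\bigr)(Y^n_t)\,dt .
\]
By invariance, $\int\ell_ne^{-2V_n}d\gamma\le\int(|\nabla V_n|^2+nr_n)\,d\gamma$, which is
bounded in $n$. Since $V<\infty$ $\gamma$-a.e., Fatou's lemma shows that the Borel set
$\{\liminf_n\ell_n<\infty\}$ has full measure. Fix $z$ in this set, and pass to a
subsequence along which $\ell_n(z)\le C<\infty$.

\emph{Step} 2 (Finite energy). Let $X$ be a solution starting from $z$, and let $T>0$. An
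equivalent change of measure does not affect finiteness of the energy. So by Girsanov's
theorem we may assume $B=0$ on $[0,T]$. Drive $Y^n$ by the same noise as $X$. Since
$\ell_n(z)<\infty$, almost surely $Y^n_t\in D$ for a.e.\ $t$.

Put $U^n=Y^n-X$ and $f^n=\partial^0V(X)-\nabla V_n(Y^n)$. By \eqref{bochner},
$f^n\in L^1(0,T;H)$ a.s. Moreover,
\begin{equation}\label{diff}
\tfrac{d}{dt}\langle U^n_t,e_k\rangle
=-\lambda_k\langle U^n_t,e_k\rangle+\langle f^n_t,e_k\rangle,\qquad U_0^n=0,
\end{equation}
so $U^n_t=\int_0^te^{(t-s)A}f^n_s\,ds$ is a bounded path in $H$. Multiply \eqref{diff} by
$\langle U^n_t,e_k\rangle$, integrate, and sum over $k$. By the monotonicity of
$\partial^0V$,
\[
|U^n_t|^2\le2\int_0^t\langle U^n_s,f^n_s\rangle\,ds\le2\int_0^t|U^n_s|\,r_n(Y^n_s)\,ds .
\]
Hence $\E\sup_{t\le T}|U^n_t|\le2e^TC/n$. By \eqref{diff} again,
$\int_0^t\langle f^n_s,e_k\rangle\,ds\to0$ in $L^1(\Omega)$ for all $t\le T$ and all $k$.

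The sequence $\nabla V_n(Y^n)$ is bounded in $L^2(\Omega\times[0,T];H)$. Let $v$ be a weak
limit point. Then $\int_0^t\langle\partial^0V(X_s)-v_s,e_k\rangle\,ds=0$ a.s.\ for all
$t\le T$ and all $k$. So $\partial^0V(X)=v$ almost everywhere, and $X$ has finite energy.
\end{proof}

\section{Application to reaction--diffusion equations}\label{s:appl}

Let $H=L^2(0,1)$, let $A$ be the Dirichlet Laplacian, and let $B$ be bounded and Borel. For
$p\ge1$ put
\[
V(x)=\int_0^1|x(\theta)|^{p+1}d\theta\in[0,\infty],
\]
as in \cite[Section~7.1]{DFRV}. Then $D=L^{2p}(0,1)$ and $\partial^0V(x)=(p+1)|x|^{p-1}x$.
The measure $\gamma$ is the law of a multiple of the Brownian bridge, so
$\int\|x\|_{L^{2p}}^{2p}\,\gamma(dx)<\infty$. This verifies the hypotheses of
Theorem~\ref{t:singular}.

Theorem~\ref{t:L2} also provides explicit starting points. The heat semigroup is a
contraction on $L^{2p}(0,1)$, and the pointwise variance of $Z_t$ is at most that of
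$\gamma$. Hence $\partial^0V\in L^2(m_z;H)$ for every $z\in L^{2p}(0,1)$. For each such $z$,
pathwise uniqueness holds among the solutions which lie a.s.\ in
$L^{2p}((0,T)\times(0,1))$ for all $T$.

\end{document}
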